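\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{exmp}[equation]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Ord}{Ord}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\DD}{\mathbb{D}}
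\newcommand{\rI}{\mathrm{I}}
\newcommand{\rO}{\mathrm{O}}
\newcommand{\rR}{\mathrm{R}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\vn}{\varnothing}

\title{Supersingular constituents and parabolic induction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a $p$-adic reductive group with connected Dynkin diagram, not of type $\SL_2(\Q_p)$ or $\SL_3(\Q_2)$.
We show that an admissible representation of $G$ on a $p$-power torsion module, if it has no supersingular constituent, is built from subquotients of proper parabolic inductions in a bounded number of steps.
It follows that an irreducible admissible unitary Banach representation is supercuspidal if and only if its reduction has a supersingular constituent.
It also follows that every non-zero mod $p$ Hecke eigenspace of a definite group has a supersingular constituent.
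We make no assumption of genericity or of finite length.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $G$ be the group of rational points of a connected reductive group over a finite extension $F$ of $\Q_p$.
By the work of Abe, Henniart, Herzig and Vign\'eras (\cite{AHHV17}), the supersingular mod $p$ representations of $G$ are the irreducible admissible ones that occur in no proper parabolic induction.
The latter condition also makes sense in characteristic zero.
We call an irreducible admissible unitary Banach representation of $G$ \emph{supercuspidal} if it is not a subquotient of the continuous parabolic induction of any admissible unitary Banach representation of a proper Levi subgroup.

For $\GL_2(\Q_p)$ the two notions are not compatible with reduction mod $p$.
The reduction of a supercuspidal representation can consist of two principal series, and the Hecke eigenspaces attached to locally reducible Galois representations have no supersingular constituent (\cite{Col10,Pas13}).
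For other groups one expects different behaviour.
The conjectures of \cite{BH15,BHHMS} predict that, for $\GL_n(F) \neq \GL_2(\Q_p)$ and $n \geq 2$, a generic Hecke eigenspace has supersingular constituents even when the local Galois representation is a sum of characters.
This raises two questions.
For which groups can supercuspidality be read off from the reduction?
For which groups does every Hecke eigenspace have a supersingular constituent?

\medskip

We answer both questions for almost simple groups, with one type left undecided.
The answers come from a structure theorem for smooth representations on torsion modules over the ring of integers $\OO$ of a finite extension $E/\Q_p$.
A \emph{constituent} is an irreducible subquotient.

\begin{thm}\label{main}
Assume that the relative Dynkin diagram of $G$ is connected, with $r \geq 1$ vertices, and that $G$ is not of type $\SL_2(\Q_p)$ or $\SL_3(\Q_2)$.
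\begin{enumerate}
\item Let $V$ be an admissible smooth representation of $G$ on a torsion $\OO$-module, with no supersingular constituent.
Then $V$ has a filtration of length at most $2^{r+2}$ in which each graded piece is a subquotient of the parabolic induction of an admissible representation of a proper Levi subgroup.
\item An irreducible admissible unitary Banach representation of $G$ is supercuspidal if and only if its reduction has a supersingular constituent.
\item A non-zero admissible mod $p$ representation of $G$ which is injective over some compact open subgroup has a supersingular constituent.
\end{enumerate}
\end{thm}

Here $G$ is \emph{of type} $\SL_n(\Q_p)$ if its relative root system is $A_{n-1}$ and its root groups have dimension one over $\Q_p$.
The content of (1) is that the filtration is finite although $V$ may have infinite length.
Theorem \ref{structure} and Corollaries \ref{banach} and \ref{dimension} give more precise statements.

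Type $\SL_2(\Q_p)$ has to be excluded, by the examples above.
We do not know whether the same is true of type $\SL_3(\Q_2)$.
For that type we prove that a counterexample to (2) can only have twists of the trivial representation and of the two intermediate generalized Steinberg representations in its reduction.

\begin{exmp}
The theorem applies to $\GL_n(F)$ for all $n \geq 2$ and all $F$, except for $\GL_2(\Q_p)$ and $\GL_3(\Q_2)$.
It applies to $\mathrm{GSp}_{2n}(F)$ for $n \geq 2$ and to the isotropic exceptional groups, with no condition on $p$ or $F$.
\end{exmp}

The global consequence is the following (the notation is explained in Subsection \ref{hecke}).

\begin{cor}\label{global}
Let $\mathbf{G}$ be a connected reductive group over a totally real field which is compact at infinity, and let $v \mid p$ be a place such that $G=\mathbf{G}_v$ is as in Theorem \ref{main}.
Then every non-zero Hecke eigenspace $S(H^v,M)[\m]$ has a supersingular constituent.
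\end{cor}

The closest earlier result is that of Hauseux, Schmidt and Sorensen (\cite{HSS18}).
They prove that a Banach representation whose reduction is parabolically induced is itself induced, under a genericity condition if $F=\Q_p$.
Hauseux (\cite{Hau16,Hau18,Hau19}) computed extensions between induced representations and determined certain chains of generic principal series, and Heyer (\cite{Hey}) computed higher extensions.
These results do not control a reduction of infinite length, or one whose constituents come from several parabolic subgroups.
Supersingular constituents of Hecke eigenspaces were known for $\GL_2$ over unramified fields under genericity conditions (\cite{BP12,HW22}), and for forms of $\GL_n$ with locally irreducible Galois representation (\cite{HKV20}).
Kozio\l\ (\cite{Koz19}) found supersingular Hecke modules in the first pro-$p$ Iwahori cohomology of principal series of $\GL_n(F)$, which gives another way to approach eigenspaces containing a principal series.

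\medskip

Our method starts from the key idea of \cite{HSS18}, which has its origin in \cite{Eme10b}.
To show that a representation is induced, one studies the counit $\Ind \Ord V \to V$ by d\'evissage, and the only obstruction lies in the first higher ordinary part of an induced representation.
In Subsection \ref{peel} we use this argument to remove, one supersingular support at a time, all constituents that do not occur in principal series.

For principal series over $\Q_p$ the obstruction does not vanish.
We therefore replace the single counit by the complex formed from the counits of all standard parabolic subgroups, and derive it.
This is an analogue of the duality complexes of Deligne--Lusztig and Aubert (\cite{DL82,Aub95}), and the cancellation in Proposition \ref{D0} is modelled on theirs.
The new feature in characteristic $p$ is a shift.
On a principal series the derived complex is concentrated in degree $\dim_{\Q_p} U-r$, where $U$ is a maximal unipotent subgroup.
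This integer is positive unless $G$ is of type $\SL_2(\Q_p)$.
The d\'evissage can then be applied to the cohomology in degree zero, which controls the part of $V$ not accounted for by inductions.

Section \ref{s2} collects the tools, Section \ref{s3} proves the structure theorem, and Section \ref{s4} contains the applications.

\subsection{Notation and conventions}

\subsubsection{Coefficients}

Let $\varpi$ be a uniformizer of $\OO$ and $k=\OO/\varpi$.
Unless Banach spaces are mentioned, a representation is a smooth representation on a torsion $\OO$-module.
It is \emph{admissible} if $V[\varpi]^H$ is finite for every open subgroup $H$.
Equivalently, its Pontrjagin dual is finitely generated over the Noetherian ring $\OO[[H]]$, for $H$ compact open.
So admissible representations form a Serre subcategory and are Artinian.
Dimensions of $p$-adic manifolds are taken over $\Q_p$.

For a unipotent $p$-adic group $N$, let $\delta_N$ be the character $g \mapsto (\det g \, |\det g|_p)^{-1} \in \Z_p^\times$, where $g$ is an automorphism of $N$ acting on its Lie algebra over $\Q_p$.

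\subsubsection{Reductive $p$-adic groups}

We fix a minimal parabolic subgroup $B=\ZZ U$, with simple roots $\Delta$, Weyl group $W$ and longest element $w_0$.
Put $r=|\Delta|$.
For $K \subset \Delta$ we have the standard parabolic subgroup $P_K=L_KN_K$, its opposite $P_K^-=L_KN_K^-$, and the Weyl group $W_K$ with longest element $w_K$.
Let $L_K'$ be the subgroup of $L_K$ generated by the root groups of $L_K$.
The group $G'=L_\Delta'$ is perfect, and $G=\ZZ G'$.

We write $\rI_K=\Ind_{P_K^-}^G$, and $\rI_J^K$ for the corresponding induction from $L_J$ to $L_K$.
These functors are exact and transitive, they commute with direct limits, and they preserve admissibility.
They are fully faithful (\cite[Thm.~5.3]{Vig16}).

For $w \in W$ we put
\[
A(w)=\{\alpha \in \Delta : w\alpha>0\}, \qquad U_w=U \cap w^{-1}U^-w, \qquad d_w=\dim U_w .
\]
Let $W^K=\{w : K \subset A(w)\}$, and let ${}^JW^K$ be the set of shortest representatives of $W_J \backslash W/W_K$.
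For $w \in W^K$, the codimension of $B^-wP_K$ in $G$ is $d_w$.

From Section \ref{s3} on, we assume that $\Delta$ is non-empty and connected.

\section{Parabolic induction and higher ordinary parts}\label{s2}

\subsection{Irreducible representations}

We recall the classification of \cite{AHHV17}, in the form valid over any field of characteristic $p$ (\cite{HV19}).
Let $\sigma$ be a supersingular representation of $L_J$.
There is a largest subset $D=D(\sigma) \supset J$ such that $\sigma$ extends to $L_D$ with $N_J \cap L_D$ acting trivially.
The extension is unique, and we still call it $\sigma$.
The set $D \setminus J$ is orthogonal to $J$, and $L'_{D \setminus J}$ acts trivially on $\sigma$.
If $J=\vn$, then $D$ is the set of $\alpha$ such that $\sigma$ is trivial on $\ZZ \cap L'_{\{\alpha\}}$.

For $J \subset Q \subset D$ we have $\rI_Q\sigma \subset \rI_J\sigma$, and
\[
\tau(J,\sigma,Q) \coloneqq \rI_Q\sigma \Big/ \sum_{\beta \in D \setminus Q} \rI_{Q \cup \{\beta\}}\sigma
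\]
is irreducible.
Every irreducible admissible representation has this form, for a unique triple up to isomorphism.
The constituents of $\rI_Q\sigma$ are the $\tau(J,\sigma,Q')$ with $Q \subset Q' \subset D$, each with multiplicity one.
In particular the lattice of subrepresentations of $\rI_J\sigma$ is distributive, and $\rI_Q\sigma \cap \rI_{Q'}\sigma=\rI_{Q \cup Q'}\sigma$.

We call $J$ the \emph{support} of $\tau(J,\sigma,Q)$.
The supersingular representations are those with support $\Delta$.
The following form of d\'evissage does not require finite length.

\begin{lem}\label{devissage}
Let $T$ be an additive functor from admissible representations of $G$ to representations of some group.
Assume that $T$ is half exact and commutes with directed unions of subrepresentations.
Then every constituent of $T(V)$ is a constituent of $T(\tau)$ for some constituent $\tau$ of $V$.
\end{lem}

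\begin{proof}
Let $\rho$ be an irreducible representation occurring in no such $T(\tau)$.
A constituent of a direct limit is a constituent of one of its terms.
By Zorn's lemma there is thus a maximal $V' \subset V$ such that $\rho$ does not occur in $T(V')$.
If $V' \neq V$, then $V/V'$ has an irreducible subrepresentation, and its preimage contradicts maximality.
\end{proof}

Taking $T=\rI_K$, we see that for admissible $\rho$ every constituent of $\rI_K\rho$ has the same support as some constituent of $\rho$.

\subsection{Higher ordinary parts}

For a representation $V$ of a unipotent $p$-adic group $N$, put
\[
\HH^i(N,V) \coloneqq \varinjlim_{N_0} H^i(N_0,V),
\]
where $N_0$ runs over the compact open subgroups and the transition maps are corestrictions.
These are the right derived functors of $\HH^0(N,-)$, and they commute with direct limits.
We use the following facts (\cite[\S3]{Eme10b}, see also \cite{Hau16}).
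\begin{itemize}
\item For a normal algebraic subgroup $N'$ there is a Hochschild--Serre spectral sequence $\HH^a(N/N',\HH^b(N',V)) \Rightarrow \HH^{a+b}(N,V)$.
\item If $N$ acts trivially on $V$, then $\HH^i(N,V)$ is $V \otimes \delta_N$ for $i=\dim N$, and is zero otherwise.
\item If $V$ is an admissible representation of $G$, then $\rO^i_KV \coloneqq \HH^i(N_K,V)$ is Emerton's $\mathrm{H}^i\!\Ord_{P_K}V$.
It is an admissible representation of $L_K$.
\item For admissible $\sigma$, the map $u:\sigma \to \HH^0(N_K,\rI_K\sigma)$ is an isomorphism.
\end{itemize}
The map $u$ is defined for any $\sigma$.
It sends $x$ to the class of the function supported on $P_K^-N_0$ with value $x$ on $N_0$.
We also write $\rO^i_K$ for the corresponding functor on representations of a Levi subgroup containing $L_K$.

The next two lemmas are forms of results of Hauseux (\cite{Hau18}) and Heyer (\cite{Hey}).
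We include proofs because we need the naturality in the first one.

\begin{lem}\label{cell}
Let $P=LN$ be a parabolic subgroup.
Let $R \subset P$ be an algebraic subgroup whose image $\bar{R}$ in $L$ is parabolic, and let $Y$ be a representation of $R$.
Then
\[
\HH^i(N,\cInd_R^PY) \simeq \Ind_{\bar{R}}^L \HH^i(R \cap N,Y).
\]
Suppose that $R \subset R'$, that $R \cap N=R' \cap N$, and that $Y$ is a representation of $R'$.
Then the inclusion $\cInd_{R'}^PY \subset \cInd_R^PY$ induces the inclusion of $\Ind_{\bar{R}'}^L$ in $\Ind_{\bar{R}}^L$.
\end{lem}

\begin{proof}
Put $Y'=\cInd_R^{RN}Y$.
As a space, $Y'$ is the union of the $\Ind_{R \cap N_0}^{N_0}Y$.
Shapiro's isomorphism is compatible with corestriction and with conjugation, so $\HH^i(N,Y') \simeq \HH^i(R \cap N,Y)$ as representations of $\bar{R}$.

Choose a compact open subgroup $L_0 \subset L$ with $L=\bar{R}L_0$.
The subgroups $N_0$ normalized by $L_0$ are cofinal.
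For these we have $H^i(N_0,\Ind_{RN}^PY') \simeq \Ind_{\bar{R} \cap L_0}^{L_0}H^i(N_0,Y')$.
In the limit this gives the isomorphism.
Under Frobenius reciprocity it corresponds to the restriction of functions from $P$ to $N$, which proves the last assertion.
\end{proof}

\begin{lem}\label{geometric}
Let $\rho$ be an admissible representation of $L_J$ and let $K \subset \Delta$.
Every constituent of $\rO^i_K\rI_J\rho$ is a constituent of
\[
\rI^K_{K \cap w^{-1}J}\Big( \big(\rO^{i-d_w}_{J \cap wK}\,\rho\big)^w \otimes \delta_{U_w}\Big)
\]
for some $w \in {}^JW^K$.
\end{lem}

\begin{proof}
The Bruhat filtration of $\rI_J\rho$ has graded pieces $\cInd_R^{P_K}\rho^w$, where $w \in {}^JW^K$ and $R=P_K \cap w^{-1}P_J^-w$.
Here $\bar{R}=L_K \cap P^-_{K \cap w^{-1}J}$.
The normal subgroup $U_w=N_K \cap w^{-1}N_J^-w$ of $R \cap N_K$ acts trivially on $\rho^w$.
The quotient $(R \cap N_K)/U_w$ is conjugate under $w$ to $L_J \cap N_{J \cap wK}$.
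The unipotent radical of $\bar{R}$ lies in $w^{-1}N_J^-w$, so it acts trivially on $\rho^w$ and on this quotient.
Now apply Lemma \ref{cell} and the Hochschild--Serre spectral sequence.
\end{proof}

\subsection{The right adjoint}

The functor $\rI_K$ has a right adjoint $\rR_K$ on the category of all representations (\cite{Vig16}).
Composing $u$ with the counit gives a natural map
\[
\theta_K:\rR_KV \to \HH^0(N_K,\rI_K\rR_KV) \to \HH^0(N_K,V).
\]
The following proposition, and the comparison of inductions in its proof, are essentially due to Hoff, Meier and Spie\ss\ (\cite{HMS}).
We prove the version that we use.

\begin{prop}\label{comparison}
Let $V$ be admissible and let $V \to \II^\bullet$ be an injective resolution in the category of all representations of $G$.
Then $\theta_K$ induces isomorphisms $H^i(\rR_K\II^\bullet) \simeq \rO^i_KV$.
\end{prop}

\begin{proof}
We omit $K$ from the notation for the groups.
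Choose $z$ in the center of $L$ that strictly contracts $N$.
Choose a compact open subgroup with an Iwahori decomposition $H=N_0^-L_0N_0$ such that $zN_0z^{-1} \subset N_0$ and $z^{-1}N_0^-z \subset N_0^-$.
Write $H_j=z^jHz^{-j}=N_j^-L_0N_j$.
Put $\Lambda=\OO/\varpi^n$ and $\sigma=\cInd_{L_0}^L\Lambda$, so that $\rI_K\sigma=\mathcal{C}_c^\infty(N^-L_0 \backslash G,\Lambda)$.

\medskip
\noindent\textbf{Step 1.}
$\rI_K\sigma \simeq \varinjlim_j \Lambda[H_j \backslash G]$.
\medskip

The transition maps send $H_jg$ to $\sum_{x \in N_{j+1} \backslash N_j}H_{j+1}xg$.
The map to $\rI_K\sigma$ sends $H_jg$ to the characteristic function of $N^-H_jg=N^-L_0N_jg$.

Let $C \subset G$ be compact.
We claim that for $j \gg 0$ and $g,g' \in C$, the sets $N^-H_jg$ and $N^-H_jg'$ are disjoint unless $H_jg=H_jg'$.
Indeed, if they meet, then $g'g^{-1} \in N_jyL_0N_j$ for some $y \in N^-$.
This element $y$ lies in the compact set $N^- \cap N_0CC^{-1}N_0L_0$, hence in $N_j^-$ for $j \gg 0$.
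So $g'g^{-1} \in H_j$.

The claim gives injectivity, because the images of a given element under the transition maps are supported on cosets with representatives in a fixed compact set.
It also gives surjectivity, because a given function supported on $N^-L_0C$ is constant on each $N^-L_0N_jg$ with $g \in C$, once $j \gg 0$.

\medskip
\noindent\textbf{Step 2.}
Passage to cohomology.
\medskip

Put $X^\bullet=\II^\bullet[\varpi^n]^H$, with the Hecke operator $h=\sum_{x \in N_0/N_1}xz$.
By Step 1,
\[
(\rR_K\II^\bullet)[\varpi^n]^{L_0}=\Hom_G(\rI_K\sigma,\II^\bullet)=\varprojlim_h X^\bullet .
\]
Since the terms of $\II^\bullet$ are injective, the telescope presentation of the direct limit in Step 1 gives an exact sequence $0 \to \varprojlim_h X^\bullet \to \prod X^\bullet \to \prod X^\bullet \to 0$.
The groups $H^i(X^\bullet)=\Ext^i_H(\Lambda,V)$ are finite, because $V$ is admissible.
Hence $H^i(\varprojlim_h X^\bullet)=\varprojlim_h H^i(X^\bullet)$.
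By Fitting's lemma, $\varprojlim_h X^\bullet \to \varinjlim_h X^\bullet$ is a quasi-isomorphism.

Now let $n$ grow and let $H$ shrink to $N_0$.
In the direct limit we obtain the map $\theta_K:\rR_K\II^\bullet \to \varinjlim_h (\II^\bullet)^{N_0}=\HH^0(N,\II^\bullet)$, which is therefore a quasi-isomorphism.
Its target computes $\HH^i(N,V)$, since injective representations of $G$ are acyclic for compact subgroups.
\end{proof}

\section{Parabolic induction and non-supersingular representations}\label{s3}

From now on $\Delta$ is non-empty and connected.

\begin{defn}
A representation of $G$ is \emph{induced in $c$ steps} if it has a filtration of length at most $c$ in which each graded piece is a subquotient of some $\rI_K\sigma$, with $K \neq \Delta$ and $\sigma$ admissible.
\end{defn}

\subsection{Constituents with non-empty support}\label{peel}

\begin{lem}\label{steinberg}
Let $(J,\sigma,Q)$ be a triple, let $D=D(\sigma)$, and let $\rho$ be the irreducible representation of $L_D$ attached to this triple.
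For $K \subset D$ and all $i$, the constituents of $\rO^i_K\rho$ have support contained in $J$.
\end{lem}

\begin{proof}
By descending induction on $Q$ and the long exact sequence, we may replace $\rho$ by $\rI_Q^D\sigma$.
We apply Lemma \ref{geometric} to the group $L_D$.
Since $J \subset Q$ and $J \perp D \setminus J$, the elements $w$ that occur lie in $W_{D \setminus J}$.
It suffices to bound the supports of the constituents of $X=(\rO^j_{Q \cap wK}\sigma)^w \otimes \delta_{U_w}$.

The group $L_Q \cap N_{Q \cap wK}$ is a direct product $N' \times N''$ with $N' \subset L_J'$ and $N'' \subset L'_{D \setminus J}$.
Hence $\rO^j_{Q \cap wK}\sigma=\HH^{j-\dim N''}(N',\sigma) \otimes \delta_{N''}$.
The group $L'_{D \setminus J}$ centralizes $N'$ and acts trivially on $\sigma$.
So all root groups of $L_{K \cap w^{-1}Q}$ that lie in $L'_{D \setminus J}$ act trivially on $X$.
By Frobenius reciprocity, $X$ embeds in the parabolic induction of its restriction to $L_{J \cap K}$, and this restriction is admissible.
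The lemma follows.
\end{proof}

\begin{prop}\label{peeling}
Let $V$ be admissible with no supersingular constituent.
There is a subrepresentation $V'$, induced in $2^r-2$ steps, such that all constituents of $V/V'$ have empty support.
\end{prop}

\begin{proof}
Let $J \neq \vn$ be maximal among the supports of the constituents of $V$.
Let $K$ be the union of $J$ and of the simple roots orthogonal to $J$.
Since $J \neq \Delta$ and $\Delta$ is connected, we have $K \neq \Delta$.
Let $V_1$ be the image of the counit $\rI_K\rO^0_KV \to V$.
We will show that no constituent of $V/V_1$ has support $J$.
The proposition then follows by induction on the number of supports.

\medskip
\noindent\textbf{Step 1.}
If $Y$ is a subquotient of $V$, then no constituent of $\rO^1_KY$ has support $J$.
\medskip

By Lemma \ref{devissage} we may assume that $Y=\tau(J',\sigma,Q)$ is irreducible.
Write $Y=\rI_D\rho$ as in Lemma \ref{steinberg}, and apply Lemma \ref{geometric} with $i=1$.
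Only $w=1$ and the simple reflections $w=s_\alpha$ with $\alpha \notin K \cup D$ can contribute.

Suppose that $w=s_\alpha$ contributes a constituent with support $J$.
Then $J \subset s_\alpha D$, so $s_\alpha J \subset \Delta$.
As $\alpha \notin J$, this forces $\alpha \perp J$, contrary to $\alpha \notin K$.

Suppose that $w=1$ contributes such a constituent.
Then $J \subset J'$ by Lemma \ref{steinberg}, so $J=J'$ by maximality.
Thus $D \subset K$, and the contribution is induced from $\rO^1_D\rho=\HH^1(\{1\},\rho)=0$.
This is again a contradiction.

\medskip
\noindent\textbf{Step 2.}
No constituent of $V/V_1$ has support $J$.
\medskip

We have $\rO^0_KV_1=\rO^0_KV$, so $\rO^0_K(V/V_1)$ embeds in $\rO^1_KV_1$.
By Step 1 it has no constituent with support $J$.
If $Y'' \subset Y' \subset V/V_1$, the exact sequence
\[
\rO^0_KY' \to \rO^0_K(Y'/Y'') \to \rO^1_KY''
\]
shows that the same holds for $\rO^0_K(Y'/Y'')$.
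On the other hand, an irreducible $\tau$ with support $J$ has $D \subset K$.
So $\tau=\rI_K\rho'$ with $\rho'$ irreducible of support $J$, and $\rO^0_K\tau=\rho'$.
Hence $\tau$ is not of the form $Y'/Y''$.
\end{proof}

\subsection{Higher ordinary parts inside a principal series}\label{principal}

Fix an irreducible admissible representation $\chi$ of $\ZZ$ and put $D=D(\chi)$.
For $Q \subset D$ and $w \in W$, write
\[
V_Q=\rI_Q\chi \subset V_\vn, \qquad \chi_w=\chi^w \otimes \delta_{U_w}, \qquad Q_w=\{w^{-1}\beta : \beta \in Q,\ w^{-1}\beta>0\}.
\]

\begin{prop}\label{PS}
Let $K \subset \Delta$ and $i \geq 0$.
\begin{enumerate}
\item We have $\rO^i_KV_\vn=\bigoplus_w \rI^K_\vn\chi_w$, the sum being over the $w \in W^K$ with $d_w=i$.
\item For $Q \subset D$, the map $\rO^i_KV_Q \to \rO^i_KV_\vn$ is injective.
Its image is the sum of the $\rI^K_{Q_w}\chi_w$ over those $w$ in (1) for which $Q_w \subset K$.
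\item If $V'$ is a sum of some of the $V_Q$, then $\rO^i_KV' \to \rO^i_KV_\vn$ is injective, and its image is the sum of the corresponding images in (2).
\item The edge map
\[
\bigoplus_{y \in W,\ d_y=i}\chi_y=\HH^i(U,V_\vn) \to \HH^0(U \cap L_K,\rO^i_KV_\vn)=\bigoplus_{w \in W^K,\ d_w=i}\chi_w
\]
kills $\chi_y$ if $y \notin W^K$, and maps $\chi_y$ isomorphically onto $\chi_y$ if $y \in W^K$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Fil_j \subset V_\vn$ consist of the functions supported on the union of the cells $B^-wP_K$ with $w \in W^K$ and $d_w \leq j$.
This union is open.

\medskip
\noindent\textbf{Step 1.}
Proof of (1).
\medskip

The graded piece $\gr_j$ is the sum of the $\cInd_{R_w}^{P_K}\chi^w$ with $d_w=j$, where $R_w=P_K \cap w^{-1}B^-w$.
We have $\bar{R}_w=L_K \cap B^-$, and $R_w \cap N_K=U_w$ acts trivially on $\chi^w$.
By Lemma \ref{cell}, $\HH^\bullet(N_K,\gr_j)$ is concentrated in degree $j$, where it is the sum in (1).
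The connecting maps vanish for degree reasons, so $\rO^i_KV_\vn=\HH^i(N_K,\gr_i)$.

\medskip
\noindent\textbf{Step 2.}
Proof of (2).
\medskip

An element $w \in W^K$ satisfies $Q_w \subset K$ if and only if $ww_K$ is the longest element of $W_QwW_K$.
So these $w$ represent $P_Q^- \backslash G/P_K$.
For such a $w$, every other cell in $P_Q^-wP_K$ has codimension less than $d_w$.
A function in $V_Q$ which vanishes on $B^-wP_K$ vanishes on $P_Q^-wP_K$.
It follows that the filtration induced on $V_Q$ has
\[
\gr_jV_Q=\bigoplus_{Q_w \subset K,\ d_w=j}\cInd_{R'_w}^{P_K}\chi^w, \qquad R'_w=P_K \cap w^{-1}P_Q^-w,
\]
and that this maps to $\gr_jV_\vn$ by the natural inclusions.

For $\beta \in Q$, the root $w^{-1}\beta$ is negative or lies in $K$.
Hence no positive root of $L_Q$ is carried into $N_K$ by $w^{-1}$, and those carried into $L_K$ are the sums of elements of $wQ_w$.
So $R'_w \cap N_K=U_w$ and $\bar{R}'_w=L_K \cap P^-_{Q_w}$.
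Lemma \ref{cell} and the argument of Step 1 now give (2).

\medskip
\noindent\textbf{Step 3.}
Proof of (3).
\medskip

We use induction on the number of summands.
Write $V'=V''+V_Q$ with $V''=\sum_aV_{Q_a}$, so that $V'' \cap V_Q=\sum_aV_{Q_a \cup Q}$.
By induction, the map $\rO^i_K(V'' \cap V_Q) \to \rO^i_KV'' \oplus \rO^i_KV_Q$ is injective for all $i$.
Its cokernel is therefore $\rO^i_KV'$.
It remains to see that the images of $\rO^i_KV''$ and $\rO^i_KV_Q$ intersect in the image of $\rO^i_K(V'' \cap V_Q)$.
This can be checked in each summand $\rI^K_\vn\chi_w$.
There it follows from distributivity and from $(Q_a \cup Q)_w=(Q_a)_w \cup Q_w$.

\medskip
\noindent\textbf{Step 4.}
Proof of (4).
\medskip

The edge map is natural for representations of $B$.
Write $y=wv$ with $w \in W^K$ and $v \in W_K$, so that $i=d_y=d_w+d_v$.
Let $Y=\cInd_{R_w}^{P_K}\chi^w$ and let $V^w \subset \Fil_{d_w}$ be its preimage.
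The summand $\chi_y$ is the $\HH^i(U,-)$ of the space of functions supported on $\bigcup_{y' \leq y}B^-y'B$, and this space lies in $V^w$.

If $v \neq 1$, then $i>d_w$ and $\HH^i(N_K,V^w)=0$, so $\chi_y$ is killed.
If $v=1$, then $\HH^i(N_K,V^w)=\HH^i(N_K,Y)$ is the summand indexed by $w$.
The edge map of $Y$ in degree $i$ is an isomorphism, because $\HH^\bullet(N_K,Y)$ is concentrated in that degree.
Finally $\chi_y \to \HH^i(U,Y)$ is an isomorphism, because the other $B$-cells of $B^-wP_K$ have codimension greater than $i$.
\end{proof}

\subsection{The complex of counits}

The functor $\rI_K$ is fully faithful, so $\rI_K\rR_KX \to X$ is the universal map to $X$ from a representation induced from $P_K^-$.
For $K' \subset K$ there is thus a unique map $\rI_{K'}\rR_{K'}X \to \rI_K\rR_KX$ over $X$, and these maps form a commutative cube.
With the usual signs we obtain a complex, functorial in $X$,
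\[
\DD(X):\quad \rI_\vn\rR_\vn X \to \dots \to \bigoplus_{|K|=r-1}\rI_K\rR_KX \to X ,
\]
in which the term indexed by $K$ has degree $-|\Delta \setminus K|$.

\begin{defn}
For a representation $V$ with injective resolution $\II^\bullet$, let $\DD^nV$ be the $n$-th cohomology of the total complex of $\DD(\II^\bullet)$.
\end{defn}

The functors $\DD^n$ take short exact sequences to long exact sequences.
For admissible $V$, Proposition \ref{comparison} gives a spectral sequence
\begin{equation}\label{ss}
E_1^{-j,i}(V)=\bigoplus_{|\Delta \setminus K|=j}\rI_K\rO^i_KV \ \Longrightarrow\ \DD^{i-j}V .
\end{equation}
It shows that $\DD^n$ commutes with directed unions of subrepresentations of an admissible representation.
So Lemma \ref{devissage} applies to $\DD^n$.

\begin{lem}\label{kernel}
Let $V$ be admissible.
The kernel of the edge map $V \to \DD^0V$ is induced in $2^r-1$ steps.
\end{lem}

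\begin{proof}
We have $E_1^{0,0}=V$, and $E_\infty^{0,0}$ embeds in $\DD^0V$.
The kernel is filtered by the images of the differentials $E_j^{-j,j-1} \to E_j^{0,0}$ for $1 \leq j \leq r$.
It therefore has a filtration with one graded piece for each $K \neq \Delta$, which is a subquotient of $\rI_K\rO_K^{|\Delta \setminus K|-1}V$.
\end{proof}

To compute $\DD^0$ we need two facts about root systems.

\begin{lem}\label{roots}
\begin{enumerate}
\item If $A \subsetneq \Delta$, then $\dim N_A \geq r$.
If equality holds, then $|A|=r-1$ and $G$ is of type $\SL_{r+1}(\Q_p)$.
\item Let $w \in W$ and $A=A(w)$.
If $wA \subset \Delta$, then $w=w_0w_A$.
In that case $U_w=N_A$ and $A(w^{-1})=wA$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), choose $\alpha \notin A$.
For each $\beta \in \Delta$, the sum of the simple roots on the path from $\alpha$ to $\beta$ is a root of $N_A$.
This gives $r$ distinct roots.
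If equality holds, there are no others and their root groups have dimension one.
Then $\alpha$ is the only simple root outside $A$, and the highest root has all coefficients equal to $1$.
So the root system is $A_r$, in which all roots are conjugate.

For (2), we check that $ww_A\alpha<0$ for every $\alpha \in \Delta$.
This is clear for $\alpha \in A$.
If $\alpha \notin A$, then $ww_A\alpha$ differs from the negative root $w\alpha$ by a combination of elements of $wA$.
Since $w\alpha$ is not in the span of $wA$, a negative coefficient survives.
So $ww_A=w_0$, and the other assertions follow.
\end{proof}

\begin{defn}
The representation $\tau(\vn,\chi,Q)$ is \emph{critical} if $G$ is of type $\SL_{r+1}(\Q_p)$ and $|D(\chi) \setminus Q|=r-1$.
It is \emph{of trivial type} if $Q=\Delta$.
In the latter case $G'$ acts trivially on it.
\end{defn}

\begin{prop}\label{D0}
Let $\tau=\tau(\vn,\chi,Q)$.
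Every constituent $\tau'$ of $\DD^0\tau$ satisfies one of the following.
\begin{enumerate}
\item $\tau'=\tau$ is of trivial type.
\item $\tau$ is critical, and $\tau'$ is a constituent of $\rI_A\chi_w$, where $|A|=r-1$ and $w=w_0w_A$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the notation of Subsection \ref{principal}.
By \eqref{ss} it suffices to examine the terms $E_2^{-i,i}(\tau)$ for $0 \leq i \leq r$.
The term $E_2^{0,0}(\tau)$ is the cokernel of $\bigoplus_{|K|=r-1}\rI_K\rO^0_K\tau \to \tau$.
It vanishes if $Q \neq \Delta$, since $\tau$ is a quotient of $\rI_Q\chi$.
So $i=0$ gives case (1), and we now fix $i$ with $1 \leq i \leq r$.

\medskip
\noindent\textbf{Step 1.}
The row $E_1^{\bullet,i}(V_\vn)$.
\medskip

The row is the total complex of the cube $K \mapsto \rI_K\rO^i_KV_\vn$.
The map from the vertex $\vn$ to the vertex $K$ is obtained by applying $\rI_K$ to a map $\rI^K_\vn\rO^i_\vn V_\vn \to \rO^i_KV_\vn$.
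Since $u$ is transitive, $\theta_\vn$ is the composite
\[
\rR_\vn\II^\bullet \to \HH^0(U \cap L_K,\rI^K_\vn\rR_\vn\II^\bullet) \to \HH^0(U \cap L_K,\rR_K\II^\bullet) \xrightarrow{\theta_K} \HH^0(U,\II^\bullet).
\]
Hence applying $\HH^0(U \cap L_K,-)$ to our map gives the edge map of Proposition \ref{PS}(4).
The source and target of our map are both induced from $\ZZ$, so it is the induction of this edge map.

The maps out of the vertex $\vn$ are therefore projections, after adjusting the identifications by automorphisms of the $\chi_w$.
They are surjective, so they determine all other maps of the cube.
Thus the cube is a direct sum over the $w$ with $d_w=i$.
The summand indexed by $w$ equals $\rI_\vn\chi_w$ at the vertices $K \subset A(w)$, with identity maps between them, and is zero elsewhere.

\medskip
\noindent\textbf{Step 2.}
The row $E_1^{\bullet,i}(\tau)$.
\medskip

For $Q' \subset D$, define a subrepresentation of $\rI_\vn\chi_w$ by
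\[
Y_w(Q',K)=
\begin{cases}
\rI_{Q'_w}\chi_w & \text{if } Q'_w \subset K \subset A(w),\\
0 & \text{otherwise.}
\end{cases}
\]
By parts (2) and (3) of Proposition \ref{PS}, the cube attached to $\tau$ is the direct sum, over the $w$ with $d_w=i$, of the cubes
\[
X_w(K)=Y_w(Q,K) \Big/ \sum_{\beta \in D \setminus Q}Y_w(Q \cup \{\beta\},K).
\]
For $K \subset K' \subset A(w)$, the map $X_w(K) \to X_w(K')$ is induced by inclusion.

\medskip
\noindent\textbf{Step 3.}
If $wA(w) \not\subset D$, then the total complex of $X_w$ is acyclic.
\medskip

Choose $\alpha \in A(w)$ with $w\alpha \notin D$.
Then $\alpha \notin Q'_w$ for all $Q' \subset D$.
So $X_w(K) \to X_w(K \cup \{\alpha\})$ is an isomorphism for every $K$ not containing $\alpha$.

\medskip
\noindent\textbf{Step 4.}
The remaining summands.
\medskip

Suppose that $A=A(w)$ satisfies $wA \subset D$.
By Lemma \ref{roots}(2) we have $w=w_0w_A$ and $i=d_w=\dim N_A$.
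Since $1 \leq i \leq r$, Lemma \ref{roots}(1) shows that $i=r$, that $|A|=r-1$, and that $G$ is of type $\SL_{r+1}(\Q_p)$.
The contribution of $w$ to $E_2^{-r,r}(\tau)$ is the kernel of
\[
X_w(\vn) \to \bigoplus_{\alpha \in A}X_w(\{\alpha\}).
\]
For $Q' \subset D$ we have $Q'_w=w^{-1}(Q' \cap wA)$.
Hence $X_w(\vn)=0$ unless $Q \cap wA=\vn$ and $D \setminus Q \subset wA$, that is, unless $D \setminus Q=wA$.
In that case $\tau$ is critical, and
\[
X_w(\vn)=\rI_\vn\chi_w, \qquad X_w(\{\alpha\})=\rI_\vn\chi_w/\rI_{\{\alpha\}}\chi_w \quad (\alpha \in A).
\]
The kernel is then $\rI_A\chi_w$, which gives case (2).
\end{proof}

\subsection{The structure theorem}

\begin{lem}\label{trivial}
If all constituents of an admissible $V$ are of trivial type, then $V$ is induced in one step.
\end{lem}

\begin{proof}
Suppose that $V^{G'} \neq V$, and let $V'/V^{G'}$ be an irreducible subrepresentation of $V/V^{G'}$.
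Then $g \mapsto g-1$ is a homomorphism from $G'$ to the abelian group $\Hom_\OO(V'/V^{G'},V^{G'})$.
It is zero because $G'$ is perfect, which is absurd.
So $G'$ acts trivially on $V$.
Hence $V|_\ZZ$ is admissible and $V$ embeds in $\rI_\vn(V|_\ZZ)$.
\end{proof}

\begin{thm}\label{structure}
Assume that $G$ is not of type $\SL_2(\Q_p)$.
Let $V$ be an admissible representation with no supersingular constituent.
\begin{enumerate}
\item If $G$ is not of type $\SL_3(\Q_2)$, then $V$ is induced in $2^{r+2}$ steps.
\item If $G$ is of type $\SL_3(\Q_2)$, then $V$ has a subrepresentation $V'$, induced in $2^{r+2}$ steps, such that every constituent of $V/V'$ is of the form $\tau(\vn,\chi,Q)$ with $D(\chi)=\Delta$ and $Q \neq \vn$.
\end{enumerate}
If $V$ is killed by $\varpi^n$, then the inducing representations may be taken to be killed by $\varpi^n$.
\end{thm}

\begin{proof}
Let $V_0$ be the quotient of $V$ provided by Proposition \ref{peeling}.
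Define $V_{m+1}$ to be the image of $V_m \to \DD^0V_m$.
By Lemma \ref{kernel}, the kernel of $V \to V_3$ is induced in $(2^r-2)+3(2^r-1)$ steps.
All constituents of the $V_m$ have empty support.
By Lemma \ref{devissage} and Proposition \ref{D0}, a constituent of $V_{m+1}$ is either of trivial type, or occurs in a representation $\rI_A\chi_w$ attached to a critical constituent of $V_m$.
In the second case its triple $(\vn,\chi_w,Q')$ satisfies $Q' \supset A$, where $|A|=r-1$.

If $G$ is not of type $\SL_{r+1}(\Q_p)$, there is no critical representation.
So all constituents of $V_1$ are of trivial type.

Suppose that $G$ is of type $\SL_{r+1}(\Q_p)$ with $r \geq 3$.
The constituents of $V_1$ have $|D \setminus Q| \leq 1<r-1$, so none of them is critical.
Thus all constituents of $V_2$ are of trivial type.

Suppose that $G$ is of type $\SL_3(\Q_p)$.
The constituents of $V_1$ have $Q \neq \vn$, so the critical ones have $D(\chi)=\Delta$.
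Take such a $\chi$, and let $A$ and $w$ be as in Proposition \ref{D0}.
Let $\alpha$ be the simple root outside $A$.
The representation $\chi^w$ is trivial on $\ZZ \cap G'$, and $\chi_w=\chi^w \otimes \delta_{N_A}$.
The sum of the roots of $N_A$ pairs to $3$ with $\alpha^\vee$.
So the element $\alpha^\vee(-1)$ of $\ZZ \cap L'_{\{\alpha\}}$ acts on $\chi_w$ by $-1$.

If $p \neq 2$, this shows that $D(\chi_w)=A$.
Then $\rI_A\chi_w$ is irreducible and not critical.
So $V_2$ has no critical constituent, and all constituents of $V_3$ are of trivial type.
If $p=2$, then $\delta_{N_A}$ is trivial mod $2$ and $D(\chi_w)=\Delta$.
So the constituents of $V_2$ are as described in (2).

Lemma \ref{trivial} now completes the proof of (1).
The inducing representations that we used are higher ordinary parts of quotients of $V$, or restrictions of such quotients.
This gives the last assertion.
\end{proof}

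\section{Parabolic induction and reduction modulo $p$}\label{s4}

\subsection{Application to Banach representations}

Let $\Pi$ be an admissible unitary $E$-Banach representation of $G$.
Choose a $G$-stable open bounded lattice $\Pi^\circ$, and put $\bar{\Pi}=\Pi^\circ/\varpi\Pi^\circ$.
Then $\Pi/\Pi^\circ$ is a divisible admissible smooth representation with the same constituents as $\bar{\Pi}$.

We use the duality of Schneider and Teitelbaum (\cite{ST02}, see also \cite[\S2.4]{Eme10a}) in the following form.
The assignment $\Pi \mapsto \Pi/\Pi^\circ$ is an equivalence from the abelian category of admissible unitary Banach representations to the quotient of the category of admissible smooth representations by those killed by a power of $\varpi$.
Under this equivalence, continuous parabolic induction corresponds to $\rI_K$ (\cite[Lem.~4.1.3]{Eme10a}).

If $\Pi/\Pi^\circ$ is a subquotient of $V$ in the quotient category, then it is an actual subquotient of $V$, because it is divisible.
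So in that case the constituents of $\bar{\Pi}$ are among those of $V$.

\begin{cor}\label{banach}
Let $\Pi$ be an admissible unitary Banach representation of $G$.
\begin{enumerate}
\item Assume that $G$ is not of type $\SL_2(\Q_p)$ or $\SL_3(\Q_2)$.
Then the following are equivalent.
\begin{enumerate}
\item $\bar{\Pi}$ has no supersingular constituent.
\item $\Pi$ has a finite filtration by closed subrepresentations in which each graded piece is a subquotient of the continuous parabolic induction of an admissible unitary Banach representation of a proper Levi subgroup.
\end{enumerate}
In particular, an irreducible $\Pi$ is supercuspidal if and only if $\bar{\Pi}$ has a supersingular constituent.
\item Assume that $G$ is of type $\SL_3(\Q_2)$, that $\Pi$ is irreducible and supercuspidal, and that $\bar{\Pi}$ has no supersingular constituent.
Then every constituent of $\bar{\Pi}$ is as in Theorem \ref{structure}(2).
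\end{enumerate}
\end{cor}

\begin{proof}
By Lemma \ref{devissage}, $\rI_K\sigma$ has no supersingular constituent if $K \neq \Delta$ and $\sigma$ is admissible.
So (b) implies (a).
For the converse, apply Theorem \ref{structure} to $V=\Pi/\Pi^\circ$.
The resulting filtration is finite, so it passes to the quotient category and gives (b).

In (2), the object $V$ is simple in the quotient category.
It is not isomorphic there to a subquotient of $V'$, since $\Pi$ is supercuspidal.
So it is isomorphic there to $V/V'$, and the assertion follows.
\end{proof}

\subsection{The case of Hecke eigenspaces}\label{hecke}

Let $V$ be an admissible representation of $G$ over $k$, and let $H$ be a uniform open subgroup.
The \emph{canonical dimension} of $V$ is the integer $e$ such that $\dim_kV^{H^{p^n}}$ grows like $p^{ne}$ (cf.\ \cite[\S2]{EP20}).
It does not increase on passing to a subquotient, and for an extension it is the maximum of the two dimensions.

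\begin{cor}\label{dimension}
Assume that $G$ is not of type $\SL_2(\Q_p)$ or $\SL_3(\Q_2)$.
Let $V$ be an admissible representation over $k$ whose canonical dimension is greater than
\[
\dim G-\min_{K \neq \Delta}\dim N_K .
\]
Then $V$ has a supersingular constituent.
This applies in particular if $V$ is non-zero and injective over some compact open subgroup.
\end{cor}

\begin{proof}
Let $\sigma$ be an admissible representation of $L_K$ over $k$.
The set $P_K^- \backslash G/H^{p^n}$ has $O(p^{n\dim N_K})$ elements.
Each of them contributes a space of dimension $O(p^{n\dim L_K})$ to the $H^{p^n}$-invariants of $\rI_K\sigma$.
So $\rI_K\sigma$ has canonical dimension at most $\dim L_K+\dim N_K=\dim G-\dim N_K$.
The first assertion now follows from Theorem \ref{structure}.

If $V$ is non-zero and injective over a compact open subgroup, then $V|_H \simeq \mathcal{C}^\infty(H,k)^s$ with $s \geq 1$ for $H$ small enough.
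So $V$ has canonical dimension $\dim G$.
\end{proof}

Theorem \ref{structure} and Corollaries \ref{banach} and \ref{dimension} together prove Theorem \ref{main}.

\medskip

Finally, let $\mathbf{G}$ be a connected reductive group over a totally real field $\mathbf{F}$, with $\mathbf{G}(\mathbf{F} \otimes \mathbb{R})$ compact.
Let $v \mid p$ and $G=\mathbf{G}(\mathbf{F}_v)$.
Fix a compact open subgroup $H^v \subset \mathbf{G}(\mathbb{A}_f^v)$ and a finite-dimensional smooth representation $M$ of $H^v$ over $k$.
Let $S=S(H^v,M)$ be the space of locally constant functions
\[
f:\mathbf{G}(\mathbf{F}) \backslash \mathbf{G}(\mathbb{A}_f) \to M
\]
such that $f(gh)=h^{-1}f(g)$ for all $h \in H^v$.
Let $\mathbb{T}$ be a commutative $k$-algebra acting on $S$ by $G$-endomorphisms, for instance a Hecke algebra away from $p$.
Let $\m \subset \mathbb{T}$ be a maximal ideal with $S[\m] \neq 0$.

\begin{proof}[Proof of Corollary \ref{global}]
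Let $H \subset G$ be a torsion-free open pro-$p$ subgroup.
The groups $\mathbf{G}(\mathbf{F}) \cap gH^vHg^{-1}$ are finite and embed in conjugates of $H$, so they are trivial.
The set $\mathbf{G}(\mathbf{F}) \backslash \mathbf{G}(\mathbb{A}_f)/H^vH$ is finite.
Hence $S|_H$ is a finite direct sum of copies of $\mathcal{C}^\infty(H,k)$, and $S$ is admissible and injective over $H$.

The action of $\mathbb{T}$ on $S$ is locally finite, so $S_\m=\bigcup_nS[\m^n]$ is a non-zero direct summand of $S$.
By Corollary \ref{dimension} it has a supersingular constituent.
This constituent occurs in $S[\m^{n+1}]/S[\m^n]$ for some $n \geq 0$.
The elements of $\m^n$ embed this quotient in a product of copies of $S[\m]$.
Since the quotient is Artinian, it embeds in a finite product.
So the supersingular constituent occurs in $S[\m]$.
\end{proof}

\end{document}
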